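\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathcal R}
\newcommand{\NR}{\mathcal{NR}}
\newcommand{\CE}{\mathcal{CE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Thx}{Theorem}
\renewcommand{\theThx}{\Alph{Thx}}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\title{Quantitative density of hyperbolicity in the real quadratic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every parameter interval of length $\eps$ in the real quadratic family contains an interval of regular parameters of length $\eps^{2+o(1)}$, uniformly in the interval. The exponent $2$ is optimal. We also show that Collet--Eckmann parameters fill a definite proportion of every interval centred at a nonisolated nonregular parameter.
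\end{abstract}

\maketitle

\section{Introduction}

\subsection{Regular and nonregular parameters}
Let $F(x;a)=1-ax^2$ with $a\in[1,2]$. A parameter is \emph{regular} if the map has an attracting cycle, and \emph{nonregular} otherwise. We write $\R$ and $\NR$ for the two sets.

Both sets are large, in different senses. Graczyk--\'Swi\k{a}tek \cite{GS} and Lyubich \cite{L1} proved the real Fatou conjecture: \emph{the open set $\R$ is dense}. Jakobson \cite{J} proved that $\NR$ has positive measure. By the work of Benedicks and Carleson \cite{BC}, so has the set $\CE$ of Collet--Eckmann parameters, for which $|\partial_xF^n(1;a)|$ grows exponentially. Lyubich \cite{L4} and Avila--Moreira \cite{AM1} completed the picture: \emph{almost every nonregular parameter is Collet--Eckmann}.

For a typical nonregular parameter, the rate at which the critical orbit returns to $0$ was found in \cite{AM1} and refined by Bylund \cite{B}, whose paper was our starting point. Regular parameters come in intervals around those for which the return is exact, and it is natural to ask how long these intervals are. At distance $\eps$ from a parameter with preperiodic critical point one finds intervals of length of order $\eps^2$ \cite{EE}. Tsujii \cite{T} showed that if $a$ is Collet--Eckmann and weakly regular, for instance Misiurewicz, then
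\begin{equation}\label{tsujii}
\Leb\big(\R\cap(a-\eps,a+\eps)\big)=O(\eps^{\beta})\qquad\text{for every }\beta<2 .
\end{equation}
Almost every nonregular parameter is of this kind \cite{AM1,AM2}. For numerical studies of the lengths we refer to \cite{F,HO}.

\subsection{Density at all scales and Theorems A and B}
The estimates above concern special or typical parameters, with constants that depend on the parameter. The density theorem concerns all parameters, but its proofs go through rigidity and give no rate. We are not aware of an earlier lower bound valid in every interval. Our main result gives one, with the best exponent.

\begin{Thx}\label{A}
There is a constant $C$ such that every interval $J\subset[1,2]$ of length $\eps\le 1/10$ contains an interval of regular parameters of length at least
\[
\eps^2\exp\Big(-C\sqrt{\log(1/\eps)}\,\log\log(1/\eps)\Big).
\]
\end{Thx}

By \eqref{tsujii} the exponent $2$ cannot be lowered, and the two bounds together give the following.

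\begin{Cor}
For almost every nonregular $a$, both the measure of $\R\cap(a-\eps,a+\eps)$ and the length of its longest component are $\eps^{2+o(1)}$ as $\eps\to0$.
\end{Cor}

The same preparations give a uniform version of Jakobson's theorem. Recall that the isolated points of $\NR$ are the period doubling parameters.

\begin{Thx}\label{B}
There is $\eta>0$ such that, for every nonisolated point $a$ of $\NR$ and every $0<r\le1$,
\[
\Leb\big(\CE\cap(a-r,a+r)\big)\ge\eta r .
\]
\end{Thx}

Positive density was known at individual parameters, such as summable ones \cite{GaoS} and saddle-node ones \cite{HY}. The point of Theorem~\ref{B} is that $\eta$ depends neither on $a$ nor on $r$.

\begin{Rem}
We do not determine the true size of the correction factor in Theorem~\ref{A}, and we give no bound for the period of the attracting cycle. The proofs rely on Lyubich's theorems on the parapuzzle and on the renormalisation horseshoe, so they do not give a new proof of the density theorem.
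\end{Rem}

\section{Reduction and outline of proof}

\subsection{Some definitions and Theorem C}
From now on we use $P_c(z)=z^2+c$, which is conjugate to $F(\cdot\,;-c)$. Its Green function is denoted $G_c$. The letters $C$ and $\theta$ stand for large and small absolute constants, and the relations $\lesssim$ and $\asymp$ hold with absolute constants.

A \emph{window} is the image $W$ of $[-2,1/4]$ under a real tuning map $\tau_W$. We allow $W=[-2,1/4]$. The right endpoint of $W$ is its \emph{root} and the left endpoint is its \emph{tip}. The interval $H(W)=\tau_W(-3/4,1/4)$ is a component of the regular set, and all components have this form. The maximal proper subwindows of $W$ are its \emph{children}. The children of $[-2,1/4]$ are called \emph{primary}. They are the doubling window $[c_*,-3/4]$, where $c_*=-1.543\ldots$, and a family of primitive windows which is dense in $[-2,c_*]$.

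We use the hyperbolicity of renormalisation in the following form.

\begin{Th}[Lyubich \cite{L4}]\label{horseshoe}
There are $K\geq1$ and a complex neighbourhood $\Omega$ of $[-2,0]$ such that the following holds for every window $u$, of period $p$ say.
\begin{enumerate}[(i)]
\item The map $\tau_u$ extends to a real-symmetric $K$-quasiconformal embedding of $\Omega$, conformal on hyperbolic components.
\item For $\sigma\in\Omega$, the map $P_\sigma$ is conjugate to a quadratic-like restriction of $P^p_{\tau_u(\sigma)}$ by a $K$-quasiconformal embedding of $\{G_\sigma<1\}$. The conjugacy is real for real $\sigma$, and depends continuously on $\sigma$ at precritical and repelling preperiodic points.
\end{enumerate}
\end{Th}

On the real line, (i) is the quasisymmetry theorem of \cite{L4}. The complex form is read off from the theorem on the global unstable foliation in the same paper. The unstable leaves form a normal family of holomorphic curves of quadratic-like maps with definite modulus. They cross the hybrid classes of $[-2,0]$, and the straightening is uniformly quasiconformal on them. The map $\tau_u$ is the holonomy to a leaf, followed by an inverse branch of renormalisation, which is conformal, and by the holonomy back. Composing the straightening conjugacies on the two leaves gives (ii).

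In particular $|H(u)|\asymp|u|$. Given $0<\eps\le1$, put $\ell=\log(10/\eps)$. Theorem~\ref{A} is reduced to the following statement.

\begin{Thx}\label{C}
Let $u$ be a window and let $J\subset\tau_u[-2,c_*]$ be an interval of length $\eps|u|$. Then $J$ meets a child of $u$ of length at least $\ell^{-C\sqrt\ell}\eps^2|u|$.
\end{Thx}

\subsection{Proof of Theorem A}
Call a length \emph{sufficient} if it is at least $\ell^{-C\sqrt\ell}\eps^2$, for a suitable $C$. Let $J'$ be the open middle third of $J$, and let $u$ be the smallest window containing $J'$. If $J'\subset H(u)$ we are done. Otherwise $J'$ meets a child $W$ of $u$ of sufficient length. This is either the doubling child, whose length is $\asymp|u|$, or a child given by Theorem~\ref{C}. Since $W$ does not contain $J'$, one of its endpoints lies in the closure of $J'$.

If this endpoint is the root, or if $|W|\le\eps/3$, then $J\cap H(W)$ has sufficient length. In the remaining case $J$ contains $(t,t+\eps/3)\subset W$, where $t$ is the tip of $W$. Theorem~\ref{C} gives a child $W'$ of $W$ of sufficient length which meets $(t+\theta\eps/2,t+\theta\eps)$. By Remark~\ref{tip} below, $|W'|\lesssim\dist(W',t)$. Hence $W'\subset J$ if $\theta$ is small, and $H(W')$ is the required interval. \qed

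\subsection{Outline of proof of Theorem C}
Consider a parameter whose critical point is periodic. Let $D$ be the phase derivative along the cycle, starting at the critical value, and let $E$ be the parameter derivative of the return of the critical point. Put $T=E/D$. The multiplier of the cycle has derivative $2DE$ in absolute value, so the Koebe one-quarter theorem gives
\begin{equation}\label{width}
|H(W)|\gtrsim\frac1{DE}=\frac{T}{E^2}.
\end{equation}
This formula for the width goes back to \cite{YGOT}. We thus look for such a parameter in $J$ with $E$ not much larger than $1/\eps$, and with $T$ not too small.

We follow the principal nest. Down to scale $\eps$ it has $O(\sqrt\ell)$ generations, so we can afford to lose a power of $\ell$ in each. The difficulty is that a generation may contain a passage, of arbitrary length $N$, near a saddle-node. Such a passage costs a factor $N$ in $E$, as we show in Section~5. In Section~4 we show that it gains a factor $N^2$ in $T$, and the two cancel in \eqref{width}.

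The exponent $2$ is not a quasisymmetric invariant, so we have to work inside each window $u$. To this end we express derivatives through ratios that can be carried over by the maximum principle.

\section{Preliminary Lemmas}

\subsection{Transfer Lemma}
Fix a window $u$ of period $p$. For $\la\in\tau_u(\Omega)$, conjugate $P^p_\la$ linearly to the form $f_\la(z)=f_\la(0)+z^2+O(z^4)$, and measure parameter lengths in units of $|u|$. We call this a \emph{renormalised family}, and put $\xi_n(\la)=f^n_\la(0)$. In the quadratic family itself $\xi_1(\la)=\la$.

Objects defined for the quadratic family are carried to every renormalised family by Theorem~\ref{horseshoe}, and keep their names. Moduli change by bounded factors, and ratios of adjacent lengths by bounded powers. The Koebe principle \cite{MS} applies to real inverse branches, since $f_\la$ is a rescaled iterate of a real quadratic polynomial.

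A \emph{section} is the holomorphic continuation of a precritical or repelling preperiodic point. If $z$ is a section and $\xi_1-z$ vanishes at the real parameter $\la_z$, its \emph{slope} at the real parameter $c$ is
\[
T(z)=\frac{|\xi_1(c)-z(c)|}{|c-\la_z|},
\]
extended to $c=\la_z$ by continuity.

\begin{Lemma}[Transfer]\label{transfer}
Let $c,\la_1,\la_2$ be real points in a fixed compact part of $\Omega$, with $|c-\la_i|\lesssim r\lesssim1$. Let $w_1,w_2$ be sections on $B(c,r)$, and let $\xi_t$ stay in $\{G_\la\le1/2\}$ there. Suppose that in the quadratic family
\begin{equation}\label{ratio}
\left|\frac{\xi_t(\la)-w_1(\la)}{\xi_t(\la)-w_2(\la)}\right|\asymp\left|\frac{\la-\la_1}{\la-\la_2}\right|\qquad(\la\in B(c,r)).
\end{equation}
Then \eqref{ratio} holds at $\la=c$ in every renormalised family.
\end{Lemma}

\begin{proof}
Choose a disc in $\Omega\cap B(c,r)$, centred at $c$ and of radius $\asymp r$, whose boundary has distance $\gtrsim r$ from $\la_1$ and $\la_2$. On the boundary both sides of \eqref{ratio} are $\asymp1$, and by quasisymmetry this remains true in the renormalised family. The zeros of $\xi_t-w_i$ correspond under $\tau_u$. They are simple, being superattracting or Misiurewicz parameters. The quotient of the two fractions is therefore holomorphic and zero-free in the image of the disc, and the maximum principle applies to it and to its inverse.
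\end{proof}

For $t=1$ and $\la_i=\la_{w_i}$, the conclusion is that $T(w_1)\asymp T(w_2)$.

\subsection{The principal nest}
Let $c\in[-2,c_*)$. We use the Yoccoz puzzle given by the two rays landing at the fixed point $\alpha<0$ and by the equipotential $G_c=1$. A piece $Z$ containing the critical value has a parapuzzle piece $\Delta(Z)$. For a critical piece $Y$ we write $\Delta(Y)=\Delta(f(Y))$. The real traces of $Z$ and $\Delta(Z)$ are denoted $I(Z)$ and $J(Z)$. A set is \emph{well inside} a topological disc if its hyperbolic diameter there is at most $C$.

The following facts are standard \cite{DH,L3,Ro,ALM}. Their use for comparing phase and parameter moduli is due to Shishikura and Lyubich.
\begin{enumerate}[(P1)]
\item Let $Y$ be critical. The pieces of depth at most that of $Y$ move holomorphically over $\Delta(Y)$. So do their pullbacks through pieces disjoint from $Y$, together with the inverse branches. If $Z\subset f(Y)$ is such a pullback, then $\Delta(Z)=\{\la\in\Delta(Y):\la\in Z_\la\}$.
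\item A holomorphic motion $h_\la$ over a disc extends to the plane, and real symmetry can be kept. Its dilatation is bounded in terms of the hyperbolic distance to the base point, and $\la\mapsto h_\la^{-1}(\xi_t(\la))$ is quasiregular with the same bound. Suppose that $f^{t-1}$ maps $Z$ univalently onto $Y$, and that $h$ follows $\partial Y$ near $\overline{\Delta(Z)}$. Then this map is a homeomorphism of $\Delta(Z)$ onto $Y$.
\end{enumerate}

Let $V_0$ and $V_1$ be the critical pieces of depths $1$ and $3$. Given $V_m$, $m\geq1$, let $g=f^{p_m}\colon U_m\to V_m$ be the central branch of the first return map. Put $U_m^0=V_m$, and $U_m^{k+1}=g^{-1}(U_m^k)$ as long as $g(0)\in U_m^k$. The \emph{cascade length} $N_m\geq1$ is the first $k$ with $g(0)\notin U_m^k$, and $V_{m+1}=U_m^{N_m}$. We write $I(U_m^k)=(-a_k,a_k)$, and omit $m$ when it is understood. After a change of sign we may assume that $g$ has a minimum at $0$.

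Put $J_m=J(U_m)$. The intervals $J(U_m^k)$, on which $g^k(0)\in V_m$, decrease to a primary window $W_m$, and every primitive primary window arises in this way. The components of $J(U_m^k)\smallsetminus J(U_m^{k+1})$ are called \emph{cells}, and on them $N_m=k$. The intervals $J_{m+1}$ are dense in $J_m\smallsetminus W_m$, and the other points of this set are nonregular. At an endpoint of $J_{m+1}$ all objects are defined by continuity. For $m=0$ we put $U_0=V_1$, $N_0=1$ and $W_0=\emptyset$, and regard $J_0=[-2,c_*]$ as a single cell.

Let $z_m\in f(U_m)$ be the preimage of $0$ under $f^{p_m-1}$, and put
\[
\la_m=\la_{z_m},\qquad T_m=T(z_m),\qquad D_m=|Df^{p_m-1}(\xi_1(c))|.
\]
At $c=\la_m$, these $T_m$ and $D_m$ are the quantities in \eqref{width}.

\begin{Th}[Lyubich {\cite[Theorems I and III]{L1}, \cite[Theorem A]{L3}}]\label{moduli}
For $m\ge1$, the annuli $V_m\smallsetminus U_m$, $\Delta(U_m)\smallsetminus\Delta(U_{m+1})$ and $\Delta(U_m)\smallsetminus\Delta(U_m^2)$ have moduli $\gtrsim m$.
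\end{Th}

Consequently, in every renormalised family,
\begin{equation}\label{decay}
|J_m|\le Ce^{-m^2/C}.
\end{equation}

\begin{Lemma}[Extension]\label{extension}
Let $1\le k\le N_m$. Every first landing branch to $U_m^k$ extends univalently onto $V_m$, and before the landing time the pullbacks of $V_m$ are disjoint from $U_m^k$.
\end{Lemma}

\begin{proof}
Suppose that such a pullback meets $U^k$. It contains a point $y\notin U^k$ of the landing orbit, so it strictly contains $U^k$. For $m\geq1$ it is then some $U^j$ with $0<j<k$, and $g^j(y)\in U^k$. This contradicts $g^{-1}(U^k)\subset U^k$. For $m=0$, every critical pullback of $V_0$ has depth at least $4$, and so lies in $V_1$.
\end{proof}

In particular the branches $f^{p_m-1}\colon f(U_m)\to V_m$ have bounded distortion. Comparing depths, we see that the pullback of $V_{m-1}$ containing $f(U_m)$ lies in $f(V_m)$.

\subsection{Comparison Lemma}
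A \emph{level} is a pair $(Y,Y')=(U_m^k,U_m^{k+1})$ with $k\le4$ and $k<N_m$.

\begin{Lemma}[Comparison]\label{comparison}
Let $(Y,Y')$ be a level.
\begin{enumerate}[(i)]
\item $Y'$ is well inside $Y$, and $\Delta(Y')$ is well inside $\Delta(Y)$.
\item Let $f^{t-1}$ map a piece $Z\subset f(Y')$, containing the critical value, univalently onto $Y$, and let $Z'\subset Z$ be the pullback of $Y'$. Then $\Delta(Z')$ is well inside $\Delta(Z)$.
\item There is a hyperbolic disc $\Delta^+\subset\Delta(Z)$ of bounded radius, containing the unit neighbourhood of $\Delta(Z')$, with the following properties. On $\Delta^+$ the hyperbolic distance from $\xi_t$ to $0$ in $Y$ is bounded. If $w_1,w_2$ are sections on $\overline{\Delta^+}$ with values in $\overline{Z'}$, then each $\xi_1-w_i$ has exactly one zero $\la_i$, and \eqref{ratio} holds on $\Delta^+$ with $\xi_1$ in place of $\xi_t$.
\end{enumerate}
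\end{Lemma}

\begin{proof}
Assume (i). The annulus $f(Y)\smallsetminus f(Y')$ moves over $\Delta(Y)$, with bounded dilatation on $\Delta(Y')$. So $Y'_\la$ is well inside $Y_\la$ for all $\la\in\Delta(Y')$. Take a motion over $\Delta(Y)$ that follows $\partial Y$ and fixes $0$. By (P2) we obtain a uniformly quasiconformal map $\Theta\colon\Delta(Z)\to Y$. Hence the distance from $\xi_t(\la)$ to $0$ in $Y_\la$, and the distance from $\la$ to $\Theta^{-1}(0)$ in $\Delta(Z)$, are bounded in terms of each other. This proves (ii).

Let $\Delta^+$ be a disc about $\Theta^{-1}(0)$, so large that on its boundary $\xi_t$ is further from $0$, by at least one unit, than any point of $Y'$. On this boundary $|\xi_1-w_1|\asymp|\xi_1-w_2|$ by the Koebe theorem, and both functions have winding number one. Their zeros lie in $\overline{\Delta(Z')}$, so (iii) follows from the maximum principle.

It remains to prove (i). The phase statement follows from Theorem~\ref{moduli}, since the modulus is halved at each central level. The parameter statement holds for $m=0$ by compactness. For $(V_1,U_1)$, and for $k\ge1$, it follows from (ii) for the preceding level. For $(V_{m+1},U_{m+1})$ it is part of Theorem~\ref{moduli} if $N_m=1$. If $N_m\ge2$, take a motion of $V_m\smallsetminus U_m$ over $\Delta(U_m)$. It has bounded dilatation on $\Delta(U_m^2)$, and by (P2) it carries this annulus to one in $\Delta(V_{m+1})$ that surrounds $\Delta(U_{m+1})$.
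\end{proof}

Let $m\geq1$ and $1\le k\le\min(N_m,5)$, and let $b$ be an endpoint of $I(f(U_m^k))$. Lemmas~\ref{comparison} and~\ref{transfer} show that, in every renormalised family,
\begin{equation}\label{ends}
T(b)\asymp T_m .
\end{equation}
In particular $|I(f(U_m))|\asymp T_m|J_m|$, so that
\begin{equation}\label{crude}
T_m\lesssim\frac1{|J_m|},\qquad D_m\lesssim\frac1{T_m|J_m|},\qquad a_k^2\gtrsim T_m\dist(c,\partial J(U_m^k)).
\end{equation}

\begin{Rem}\label{tip}
Each primitive primary window lies in some $J_1$. By Lemma~\ref{comparison}(ii), $J_1$ is well inside a parapuzzle piece that does not contain $-2$. Hence $|W|\lesssim\dist(W,-2)$, and this estimate passes to every renormalised family.
\end{Rem}

\subsection{Cascade Lemma}
Let $m\geq1$ and $W=W_m$. The maps $g\colon U\to V$ form a full quadratic-like family over $\Delta(U)$, and we straighten it as in \cite{DH} and \cite[\S3]{L3}. At the centre $\la_m$, let $V'$ be a hyperbolic disc in $V$, of bounded radius, containing the unit neighbourhood of $U$. The annulus $V'\smallsetminus g^{-1}(V')$ is uniformly quasiconformally equivalent, respecting the dynamics on the boundary, to $\{\Gamma/2<\log|z|<\Gamma\}$ for some $\Gamma\gtrsim1$. It moves holomorphically, with bounded dilatation on $\Delta(U^2)$.

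We obtain a real-symmetric embedding $\chi$ of $\Delta(U^2)$, and uniformly quasiconformal conjugacies on $U$ between $g$ and $P_\sigma$, $\sigma=\chi(\la)$. They send $\partial U$ into $\{\Gamma/2\le G_\sigma\le\Gamma\}$. The map $\chi$ is conformal on hyperbolic components. It is uniformly quasiconformal: off the little Mandelbrot set by \cite[\S3]{L3}, on it by \cite{L2}, and then everywhere by Bers' gluing lemma.

For $N=N_m\ge6$ put
\[
k=\min\big(N-1,\max(1,\lceil\log_2\Gamma\rceil)\big),\qquad n=N-k .
\]

\begin{Lemma}[Cascade]\label{cascade}
The following holds in every renormalised family, for some absolute $n_0$.
\begin{enumerate}[(i)]
\item We have $a_{j+1}\le(1-\theta)a_j$ for $j\le\min(k+1,N-1)$. Moreover $a_2\gtrsim1/D_m$ and $2^k\lesssim\log(CD_m)$.
\item If $n\ge3$, then $a_{k+2}\asymp a_k\asymp1/D_m$. For $k<j\le N-2$, the map $g^{j-k}\colon(a_{j+1},a_j)\to(a_{k+1},a_k)$ has bounded distortion on a definite neighbourhood of its domain.
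\item Let $n\ge n_0$, and put $\delta=a_{N-2}-a_{N-1}$ and $d=\dist(c,W)$. If $c$ is on the side of the root, then
\[
d\asymp|W|n^{-2},\qquad |c-\la_m|\asymp|W|,\qquad \delta\asymp|g(0)| .
\]
If $c$ is on the side of the tip, then
\[
d\le Ce^{-n/C},\qquad \delta\asymp|g(0)|\,\frac{d}{|c-\la_m|}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Under the conjugacy, $a_j$ becomes a real point of potential $\asymp2^{-j}\Gamma$, and the potential is exactly halved from $a_j$ to $a_{j+1}$. The critical value $\sigma$ has potential $\asymp2^{-N}\Gamma$. The bounds on ratios of the $a_j$ in (i) and (ii) are elementary for $P_\sigma$, and are quasisymmetrically invariant. Also $a_1/a_k\gtrsim\exp(2^k/C)$. For $1\le j\le k$ and for $j=2$ we have $D_ma_j^2\asymp a_{j-1}-g(0)\gtrsim a_j$. This gives the rest of (i), and $D_ma_k\asymp1$ in (ii). The branch in (ii) extends monotonically onto $(a_{k+2},a_{k-1})$, so the Koebe principle applies.

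For large $n$ we have either $\sigma-1/4\asymp n^{-2}$ or $-2-\sigma\asymp4^{-n}$. In the first case, the map $\tau_u\circ\chi^{-1}$ is uniformly quasiconformal on a fixed disc about $1/4$, and conformal in the main cardioid. Its Beltrami coefficient $\mu$ is thus supported in a cusp $|y|\lesssim|x|^{3/2}$, and $\int|\mu(\sigma)|\,|\sigma-1/4|^{-2}\,dA\le C$. By the Teichm\"uller--Wittich estimate \cite[V.6]{LV}, the map changes distances from $1/4$ by a factor $\asymp|W|$. This gives $d\asymp|W|n^{-2}$. The other two relations are clear for $P_\sigma$.

In the second case the bound for $d$ follows from H\"older continuity. Let $\beta$ be the positive fixed point. Then $\delta\asymp|g(0)+\beta|$, since this holds for $P_\sigma$. Finally $|\sigma+\beta(\sigma)|\asymp|\sigma+2|$ near $-2$. We apply Lemma~\ref{transfer} to the sections $-\beta$ and $0$, with $\tau_u\circ\chi^{-1}$ in place of $\tau_u$.
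\end{proof}

\subsection{Returns near the boundary}
Let $k<N_m$, and put $I=I(U_m^k)=(-a,a)$ and $I'=I(U_m^{k+1})$. Assume that $I'$ has definite space in $I$ and, if $k\geq1$, that $I$ has definite space in $I(U_m^{k-1})$. The first landing branches to $I$ then have bounded distortion. A \emph{return domain} is a component, other than $I'$, of the domain of the first return map to $I$.

A point $w$ is \emph{$I'$-precritical} if its orbit enters $I'$ for the first time at $0$. We write $D(w)$ for the absolute value of the derivative up to that time, with $D(0)=1$.

For $m\geq2$ and $k=0$, we call a return domain \emph{special} if it returns by the central branch of generation $m-1$. For $m=0$ the only return domains are the two branches of $f^2$, and we call these special too.

\begin{Lemma}\label{fence}
Let $y$ belong to a return domain. There is a point $e$ between $0$ and $y$, with $a-|e|\lesssim a-|y|$, which is of one of two kinds. Either $e$ is an endpoint of that domain, or $e$ is $I'$-precritical with $D(e)\lesssim a/(a-|y|)$, and before reaching $0$ its orbit visits $I$ only in special domains.
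\end{Lemma}

\begin{proof}
Let $y>0$. If $y\le(1-\theta)a$ take $e=0$. Suppose next that the domain is not special. Its image under $f$ is a landing domain. By comparison of depths, the extension of this landing domain onto $V_{m-1}$, or onto $U_m^{k-1}$ if $k\geq1$, lies in $f(U_m^k)$. By the Koebe principle the return domain has bounded hyperbolic length in $I$, and we take its left endpoint.

Let the domain be special with $m\ge2$, and use the notation of generation $m-1$, so that $a=a_N$. Then $-a_{N-1}<g(0)<-a$. Let $\psi$ be the positive inverse branch of $g$. The right endpoint of the domain is $\psi(a)$, and we may assume $\psi(a)>(1-\theta)a$. Since $|Dg(x)|\asymp D_{m-1}|x|$, this forces $a_{N-1}\asymp a\asymp1/D_{m-1}$.

Now $\psi$ maps $(g(0),a_0)$ into $(0,a_1)$. So on $[0,a]$ its iterates have bounded distortion, and it contracts the hyperbolic metric of $(g(0),a_0)$ by a definite factor. Its fixed point $\beta$ satisfies $a-\beta\lesssim a-\psi(a)\le a-y$. The distances $\beta-\psi^j(0)\asymp a|D\psi^j(0)|$ tend to $0$ with bounded ratios, and we take for $e$ a suitable $\psi^j(0)$. For $m=0$ the same argument applies to the branch of $f^2$ at $\alpha$.
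\end{proof}

\section{Induction Step}

In this section we bound $T_{m+1}$ from below in terms of $T_m$.

\subsection{Short cascades}
Let $m\ge1$ and $N=N_m\le5$. In this subsection we write $V=U_m^{N-1}$ and $U=U_m^N$, so that $g(0)\in V\smallsetminus U$. Put $\hat V=V_{m-1}$ if $N=1$, and $\hat V=U_m^{N-2}$ otherwise. The map $g$ extends to a double cover $\hat U\to\hat V$ with $\hat U\subset V$. Lemma~\ref{comparison} applies to $Z=f(\hat U)$, and we let $\Delta^+$ be the resulting disc.

The piece $\Delta(U)$ may be very thin near the real line. The next lemma shows that real branches are not affected by this.

\begin{Lemma}\label{continuation}
All real first landing branches to $U$ continue holomorphically over the union of the discs $B(c,\theta\dist(c,\partial J(U)))$, $c\in J(U)$. If $z$ is the precritical point or an endpoint of a real landing domain in $f(U)$, then $\xi_1-z$ has only one zero there. The same holds for $m=0$, with $U=V_1$.
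\end{Lemma}

\begin{proof}
The discs lie in $\Delta(\hat U)\subset\Delta(V)$, by Lemma~\ref{comparison}(ii). A real landing branch is composed of landing branches to $V$, which move over $\Delta(V)$, and of square roots. It continues as long as the critical value avoids the closures of the pieces $L=f(V')$, where $V'$ is a complex return domain meeting the real line.

Only pieces $L\subset f(\hat U)$ can be met. By Lemma~\ref{extension}, such an $L$ has an extension $\hat L$ which is disjoint from $f(U)$ and is mapped univalently onto $\hat V$. So $\Delta(L)$ is well inside $\Delta(\hat L)$, which does not contain $c$. Hence $\diam\Delta(L)\lesssim\dist(c,\Delta(L))$. Since $\Delta(L)$ contains real points outside $J(U)$, we get $\dist(c,\Delta(L))\gtrsim\dist(c,\partial J(U))$.

Take the union of the discs with $\Delta(U)$, and fill in the holes. The holes miss the real line, so this simply connected domain still avoids every $\overline{\Delta(L)}$. The branches are therefore single-valued on it. A zero of $\xi_1-z$ lies in $\Delta(U)$, and it is unique by (P1) and Lemma~\ref{comparison}(iii). For $m=0$ the discs lie in $\Delta(V_1)$, whose boundary rays land at $c_*$ nontangentially to the real line.
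\end{proof}

\begin{Lemma}\label{short}
In every renormalised family, $T_1\asymp1$, and $T_{m+1}\asymp T_m$ if $N_m\le5$.
\end{Lemma}

\begin{proof}
We work in the quadratic family, first with $m\geq1$. Put $z=z_{m+1}$ and $x=g(0)$, and let $I(V)=(-a,a)$. Let $b$ be the endpoint of $I(f(U))$ on the same side of $z_m$ as $c$.

We first find a section $e$ on $\overline{\Delta^+}$, with values in $\overline{f(U)}$, such that $c$ lies between $e$ and $b$ and $|e-b|\lesssim|c-b|$. If $|x|\le(1-\theta)a$ take $e=z_m$. Otherwise apply Lemma~\ref{fence} to $x$, and pull the resulting point back to $f(U)$. We check that it continues over $\overline{\Delta^+}$ when $\theta$ is small.

Special domains are disjoint from $\hat U$, so they move over $\Delta(\hat U)$. Suppose that the critical value meets $\overline{f(V')}$ for some $\la\in\overline{\Delta^+}$, where $V'$ is the return domain of $x$. Then $g(V')$ meets a bounded hyperbolic neighbourhood of $0$ in $\hat V$. By Lemma~\ref{extension} it is contained in one. This also holds at $c$, because the motion over $\Delta(V)$ has bounded dilatation on $\Delta^+$. So $V'$ lies in a bounded neighbourhood of $0$ in $\hat U\subset V$, which contradicts $|x|>(1-\theta)a$.

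By Lemma~\ref{comparison}(iii),
\begin{equation}\label{eb}
\left|\frac{\la-e(\la)}{\la-b(\la)}\right|\asymp\left|\frac{\la-\la_e}{\la-\la_b}\right|\qquad(\la\in\Delta^+).
\end{equation}
If $z=e$ we are done. Otherwise $z$ lies between $e$ and $b$ for real parameters in $J(U)$. Put $d=|c-\la_b|$. Then $|\la_e-\la_b|\asymp d$ by \eqref{eb}. Also $|\la_z-\la_b|\asymp d$, because $J_{m+1}$ is well inside $\Delta(U)$. Lemma~\ref{comparison}(iii), applied at $\la_m$ to the two endpoints of $I(f(U))$, shows that $\la_m$ has distance $\asymp|J(U)|$ from both ends of $J(U)$. Moreover $\la_e$ lies between $\la_m$ and $\la_b$.

Let $\la'$ be the real point at distance $\theta d$ from $\la_e$, on the side away from $\la_b$. The segment spanned by $\la'$, $c$ and $\la_z$ has length $\asymp d$, and distance $\gtrsim d$ from $\partial J(U)$. By Lemma~\ref{continuation}, the function
\[
\Phi=\frac{\la-z}{\la-b}=1-\frac{z-b}{e-b}\Big(1-\frac{\la-e}{\la-b}\Big)
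\]
is holomorphic in a $\theta d$-neighbourhood of this segment, and has the single zero $\la_z$. The quotient $(z-b)/(e-b)$ omits $0$ and $1$, and lies in $(0,1)$ at $c$. By Schottky's theorem and \eqref{eb}, $\Phi$ is bounded in a smaller neighbourhood.

At $\la'$, the point $e$ separates the critical value from $z$. So $|\Phi(\la')|\ge|\la'-e|/|\la'-b|\gtrsim1$. Harnack's inequality, applied to the zero-free function $\Phi/(\la-\la_z)$, gives
\[
|\Phi(\la)|\asymp\frac{|\la-\la_z|}{d}\asymp\left|\frac{\la-\la_z}{\la-\la_b}\right|\qquad(\la\in B(c,\theta d)).
\]
By Lemma~\ref{transfer} and \eqref{ends}, $T_{m+1}\asymp T(b)\asymp T_m$ in every renormalised family.

Now let $m=0$. The section $0$ has slope $\asymp1$ in every renormalised family, and we compare with it. Suppose that $c$ is close to $c_*$, and let $b$ be the right endpoint of $I(f(V_1))$. The pullbacks by $f^2$ of the points $-\psi^j(0)$ of Lemma~\ref{fence} are sections $e$ on a fixed neighbourhood of $c_*$. They converge geometrically to $b$, and $\la-b(\la)$ has a simple zero at $c_*$. So \eqref{eb} holds, and the argument above gives $T_1\asymp T(b)\asymp1$.

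If $c$ is not close to $c_*$, then $\la-z(\la)$ is bounded, with a single zero, on a definite neighbourhood of the segment from a fixed $\la'<-2$ to $c$ and $\la_z$. It is bounded away from zero at $\la'$, since $z(\la')$ lies in the convex hull of the Julia set. Harnack's inequality and Lemma~\ref{transfer} again give $T_1\asymp1$.
\end{proof}

\subsection{Long cascades}
Now let $N=N_m\ge6$, and return to the notation $V=V_m$, $U=U_m$. Let $Q$ be the cell containing $c$. Put $t=(N-1)p_m$, so that $y=\xi_t(c)\in U\smallsetminus U^2$.

Suppose that $y$ lands in $U^2$. Let $Z\subset\hat Z$ be the pullbacks of $U^2$ and $V$ to the critical value along the first landing. They are univalent by Lemma~\ref{extension}, since $g^j(0)\in U^2$ for $j\le N-2$. By comparison of depths, $\hat Z\subset f(U^N)$. We call $J(Z)$ a \emph{first interval} of $Q$. Each $J_{m+1}\subset Q$ lies in a first interval.

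A \emph{first section} is the continuation of a $U^2$-precritical point, or of a preimage of $\alpha$ whose orbit avoids $U^2$. These are defined over $\Delta(U^2)$.

\begin{Lemma}\label{segments}
There is a class of \emph{admissible} segments $\Sigma\subset\overline Q$ with the following properties. Every first interval lies in one of them, and $O(1+\log(a_1/a_2))$ of them cover $\overline Q$. Each satisfies $|\Sigma|\lesssim\dist(\Sigma,W_m)$. If $w$ is a first section and $\xi_t-w$ vanishes at $\la_w\in\Sigma$, then it has no other zero within distance $\theta|\Sigma|$ of $\Sigma$, and in every renormalised family
\begin{equation}\label{seg}
\frac{|\xi_t(c)-w(c)|}{|\xi_t(c)|}\asymp\frac{|c-\la_w|}{|\Sigma|}\qquad(c\in\Sigma).
\end{equation}
\end{Lemma}

\begin{proof}
Take a real-symmetric motion $h_\la$ of the plane over $\Delta(U^3)$, based in $Q$, which follows $\partial V$, $\partial U^3$ and all first sections. It fixes $0$, and has bounded dilatation on $\Delta(U^4)$. The map $\Psi(\la)=h_\la^{-1}(\xi_t(\la))$ is proper and uniformly quasiregular from the annulus $\Delta(U^{N-1})\smallsetminus\overline{\Delta(U^{N+2})}$ onto the annulus $V\smallsetminus\overline{U^3}$. It is therefore an unbranched covering, and it maps $\overline Q$ homeomorphically onto $\pm[a_2,a_1]$.

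Call $\Sigma$ admissible if $\Psi(\Sigma)=\pm[s,s']$ with $1+\theta\le s'/s\le C$. The covering claim is clear. The image of a first interval is well inside a piece that does not contain $0$, so it lies in such a segment.

Since $U$ is well inside $V$ and $U^3$ is well inside $U^2$, the $\theta s$-neighbourhood of $\Psi(\Sigma)$ lies in $V\smallsetminus\overline{U^3}$. It lifts to a neighbourhood of $\Sigma$ of definite relative width, disjoint from $W_m$. On the boundary of a slightly smaller neighbourhood, $|\xi_t-w|\asymp|\xi_t|$ by the quasisymmetry of $h_\la$. Inside, $\xi_t$ has no zero and $\xi_t-w$ has exactly one. The maximum principle gives \eqref{seg} throughout this neighbourhood. We conclude by Lemma~\ref{transfer}, with $w_2=0$ and with a point $\la_2$ at distance $\asymp|\Sigma|$ from $\Sigma$.
\end{proof}

\subsection{The transversality estimate}
Fix a small $\eps$ and a renormalised family. We consider parameters $c\in\overline{J_{m+1}}$ satisfying
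\begin{equation}\tag{H}
|J_j|\ge\eps^2\quad\text{and}\quad\dist(c,W_j)\ge\eps^2\qquad(1\le j\le m).
\end{equation}
By \eqref{decay} this implies $m\lesssim\sqrt\ell$.

\begin{Prop}\label{slope}
Assume \emph{(H)}. Then $D_j\lesssim\eps^{-3}$ for $j\le m$, and
\[
T_{m+1}\ge\ell^{-C(m+1)}\prod_{j\le m}N_j^2 .
\]
If $N_m\ge6$, the right-hand side may be multiplied by $\dist(c,W_m)/|Q|$.
\end{Prop}

\begin{proof}
We use induction on $m$. By the induction hypothesis $T_m\ge\eps$, so $D_m\lesssim\eps^{-3}$ by \eqref{crude}. In view of Lemma~\ref{short} we may assume $N=N_m\ge6$. In Lemma~\ref{cascade} we then have $k\lesssim\log\ell$.

Let $J(Z)\supset J_{m+1}$ be the first interval, let $z$ be the precritical point of $Z$, and let $\Sigma\supset J(Z)$ be admissible. Lemma~\ref{comparison}, applied to $\hat Z$, gives $T_{m+1}\asymp T(z)$. Put $\Lambda=|Dg^{N-2}(g(0))|$. By the Koebe theorem and \eqref{seg},
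\begin{equation}\label{Tlong}
T_{m+1}\asymp\frac{|y|}{D_m\Lambda|\Sigma|}.
\end{equation}
Put $d=\dist(c,W_m)$. We claim that
\begin{equation}\label{claim}
\frac{|y|}{\Lambda}\ge\ell^{-C}N^2\,|g(0)|\,\frac{d}{|c-\la_m|}.
\end{equation}

At each point $x=g^j(0)$, $j\ge1$, of the cascade we have $|Dg(x)|\lesssim|g(x)|/|x|$. If $n<n_0$, then $N\lesssim\log\ell$ and $\Lambda\le C^N|y|/|g(0)|$. Since $d\le|c-\la_m|$, this proves \eqref{claim}.

If $n\ge n_0$, we use the same bound for the last $k-1$ steps, and Lemma~\ref{cascade}(ii) for the earlier ones. This gives $\Lambda\lesssim C^k|y|/\delta$. On the side of the root, \eqref{claim} follows from Lemma~\ref{cascade}(iii) and $N\le(k+1)n$. On the side of the tip it follows from the same lemma, because $d\geq\eps^2$ forces $N\lesssim\ell$.

Finally $|g(0)|\asymp D_mT_m|c-\la_m|$. So \eqref{Tlong} and \eqref{claim} give
\[
T_{m+1}\ge\ell^{-C}N^2T_m\,\frac d{|\Sigma|},
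\]
and $|\Sigma|\lesssim\min(d,|Q|)$.
\end{proof}

\section{Main Precritical Lemma}

We now show that precritical points with small derivative can be found at every scale. The argument takes place in the phase space of a single real map in a renormalised family.

\begin{Def}
For a critical piece $Y$, let $A(Y)$ be the least constant with the following property. Let $x$ be a real preimage of $\alpha$ whose orbit avoids $I(Y)$, and let $0<r\le1$. Then there is an $I(Y)$-precritical point $w$ with $|w-x|\le r$ and $D(w)\le A(Y)/r$.
\end{Def}

\begin{Lemma}[Main Precritical Lemma]\label{precritical}
Assume \emph{(H)}. Then
\[
A(V_{m+1})\le\ell^{C(m+1)}\prod_{j\le m}N_j ,
\]
and if $N_m\geq2$ then $A(U_m^2)\le\ell^{Cm}\prod_{j<m}N_j$.
\end{Lemma}

\begin{proof}
We pass from $I=I(U^j)=(-a,a)$ to a smaller interval $I'$ by steps of two kinds. In a \emph{simple step} $I'=I(U^{j+1})$, and the spaces are definite as in Section~3.5. In a \emph{long step} $j=k$ and $I'=I(U^N)$, in the situation of Lemma~\ref{cascade}(ii). We show that a simple step multiplies $A$ by at most $C$, and a long step by at most $CN$. By Lemma~\ref{cascade}(i), each generation needs $O(\log\ell)$ simple steps and at most one long step. So this proves the lemma. Write $A$ for the constant of $I$.

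In a simple step, the \emph{Markov domains} are the return domains. In a long step they are the return domains together with their pullbacks by $g^i$, $i<n$. Each is mapped diffeomorphically onto $I$, avoiding $I'$ on the way. A preimage of $\alpha$ in $\overline I\smallsetminus I'$ is \emph{marked} if it lies in no Markov domain. The endpoints of the Markov domains are marked.

\smallskip
\emph{Marked points in a simple step.} Let $b$ be marked and $0<r\le a$. We claim that there is an $I'$-precritical point $w$ within distance $r$ of $b$, with $D(w)\lesssim A/r$. If $|b|\le r$ take $w=0$. Otherwise note that the orbit of $f(b)$ avoids $I$. Choose an $I$-precritical point within distance $\theta r|b|$ of $f(b)$, and let $w$ be its preimage near $b$. Then $D(w)\lesssim A/r$. If $w$ belonged to $I'$ we would have $g(w)=0$, and by the Koebe principle $w$ would be at a definite relative distance from $\partial I'$. For small $\theta$ this is impossible, so $w$ is $I'$-precritical.

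\smallskip
\emph{Marked points in a long step.} Let $b>0$ be marked and $0<r\le a-b$. We claim the same, with $D(w)\lesssim NA/r$. Again we may assume $r<b$. Let $b\in[a_{i+1},a_i]$.

Suppose first that $r\le a_i-a_{i+1}$. The map $g$ has bounded distortion on $B(b,\theta r)$, and Lemma~\ref{cascade}(ii) controls the remaining iterates. So $g^{i-k}$ has bounded distortion there, and it maps $b$ to a point which is marked for the simple step. We apply the previous claim and pull back.

If $r>a_i-a_{i+1}$, note that $[b,b+r/2]$ meets at most $N$ of the intervals $[a_{i'+1},a_{i'}]$. So one of these has length $\gtrsim r/N$. If it contains $b$ we keep $b$, and otherwise we replace $b$ by its left endpoint. We then apply the case just treated with radius $\theta r/N$.

\smallskip
\emph{General points.} Let $x$ be a preimage of $\alpha$ avoiding $I'$, and let $0<r\le1$. If $x$ never enters $I$, we use the constant $A$. Otherwise let $x_0$ be its first entry, and let $x_1,\dots,x_q$ be the successive images of $x_0$ under the Markov branches. The point $x_q$ is marked. The branch $G_i$ taking $x$ to $x_i$ is a diffeomorphism onto $I$, and we put
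\[
s_i=\frac{\dist(x_i,\partial I)}{|DG_i(x)|}.
\]
Each Markov branch is $x\mapsto x^2$, or a composition of two such maps, combined with maps of bounded distortion. Since $|x-b|\le|x^2-b^2|/|x|$ when $xb\geq0$, we obtain for $i<q$ a marked point $b_i$ with
\begin{equation}\label{near}
|x_i-b_i|\le C_1s_{i+1}|DG_i(x)|.
\end{equation}
Put $M=8C_1$, and then choose $\theta$ small.

If $s_0<\theta r$, an endpoint of the landing domain of $x$ lies within $r/2$ of $x$, and we use the constant $A$ there. Otherwise let $i$ be the last index with $s_i\ge\theta r$.

Suppose that $i=q$, or that $s_i>M\theta r$. Take $b=x_q$ in the first case and $b=b_i$ in the second. By \eqref{near}, the ball of radius $\theta r|DG_i(x)|/4$ about $b$ lies within bounded hyperbolic distance of $x_i$ in $I$. Its pullback by $G_i$ lies within $r$ of $x$. We find a precritical point in this ball by the claims above, and pull it back with bounded distortion.

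In the remaining case $\theta r\le s_i\le M\theta r$. If $x_i\in I(U^{j+1})$ take $e=0$, and otherwise take the point $e$ of Lemma~\ref{fence}. It lies within bounded hyperbolic distance of $x_i$. Either $e$ is itself precritical with $D(e)\lesssim1/\dist(x_i,\partial I)$, or $e$ is marked and we apply the claims with radius $\dist(e,\partial I)/2$. The pullback of the resulting point lies within $Cs_i\le r$ of $x$, and its derivative satisfies the required bound.

\smallskip
\emph{The first step.} It remains to start the induction, with $I=I(V_0)$ and $I'=I(V_1)$. The constant $A$ was only used to produce $I'$-precritical points near points whose orbits avoid $I$. Here these are endpoints of landing domains. The landing domains are adjacent, and their lengths decrease geometrically towards the ends of the real Julia set. Pull back the points $\pm\psi^j(0)$ of Lemma~\ref{fence} by the landing branches. This gives, on either side of each such endpoint and at every scale $r$, an $I'$-precritical point with $D\asymp1/r$. At $\partial I'$ we use the side away from $I'$. The argument above now gives $A(V_1)\le C$.
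\end{proof}

\section{Proof of Theorem C}

Fix a renormalised family and an interval $J\subset J_0$ of length $\eps$. If $\eps\geq\eps_0$, the theorem follows from the density of the primary windows and from Theorem~\ref{horseshoe}(i). So let $\eps$ be small.

\subsection{Closing the critical orbit}
The next lemma turns a precritical point near the critical orbit into a parameter with periodic critical point.

\begin{Lemma}\label{closing}
Let $Y\subset Y^*$ be among the pieces $U_m^j$, $j\geq1$, and let $I(Y^*)=(-a^*,a^*)$. Suppose that, at the real parameter $c$, the point $x=\xi_t(c)$ is a preimage of $\alpha$ whose orbit avoids $Y$. Assume the following on $B(c,\rho)$:
\begin{enumerate}[(a)]
\item $\xi_t$ is bounded, and $x$, $a^*$ and the real landing branches to $Y$, extended to $Y^*$, continue holomorphically;
\item $\xi_t-x$ vanishes only at $c$, with derivative of modulus $E_0$;
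\item the numbers $\rho$, $E_0$, $a^*$ and $1/A(Y)$ are at least $\eps^C$ at $c$.
\end{enumerate}
Then there is a real $\la'$ with $|\la'-c|\le\rho/\ell$ such that $\xi_t(\la')$ is $I(Y)$-precritical, and the parameter derivative in \eqref{width} satisfies $E\lesssim\ell A(Y)/\rho$.
\end{Lemma}

\begin{proof}
By Harnack's inequality, a zero-free function on $B(c,\rho)$ which is at most $\eps^{-C}$ in modulus, and at least $\eps^{C}$ at $c$, is constant up to a bounded factor on $B'=B(c,\rho/\ell)$. Thus $|\xi_t-x|\asymp E_0|\la-c|$ on $B'$.

Put $r=\theta E_0\rho/\ell$, and choose an $I(Y)$-precritical point $w$ with $|w-x|\le r$ and $D(w)\le A(Y)/r$ at $c$. The function $w-x$ is bounded and zero-free, so $|w-x|\lesssim r$ on $B'$. By Rouch\'e's theorem, $\xi_t-w$ has a unique zero $\la'$ in $B'$, and it lies in the half disc. It is real by symmetry. By Cauchy's estimate the derivative there is $\lesssim E_0$.

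Let $w_+$ be the image of $a^*$ under the inverse branch that takes $0$ to $w$. For real parameters $D(w)\asymp a^*/|w_+-w|$, by Lemma~\ref{extension}. Both $a^*$ and $w_+-w$ are zero-free, and at least $\eps^C$ at $c$. So $D(w)$ at $\la'$ is comparable to its value at $c$. Hence $E\lesssim E_0A(Y)/r\lesssim\ell A(Y)/\rho$.
\end{proof}

\subsection{Descending the nest}
We may assume that every primary window meeting $J$ is shorter than $\eps^{3/2}$. We construct intervals $J=X_0\supset X_1\supset\cdots$ with $X_m\subset J_m$ and $|X_{m+1}|\ge\ell^{-C}|X_m|$, until we find the desired window. By \eqref{decay} the construction stops with $m\lesssim\sqrt\ell$. In particular $|X_m|\ge\eps^{5/4}$ throughout.

Given $X_m$, choose a subinterval $X$ with $|X|\asymp|X_m|$ whose distance from $\partial J_m$ and from $W_m$ is at least $|X|$. Then (H) holds on $X$. Put $\Pi=\prod_{j<m}N_j$. By Proposition~\ref{slope} and \eqref{crude} we have $\Pi\le\eps^{-C}$, and by Lemma~\ref{cascade} we have $N_m\le\eps^{-C}$ on $X$. So the constants $A$ below are at most $\eps^{-C}$.

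We shall stop when we have found the centre $\la'\in X$ of some $J_{m+1}$ at which
\begin{equation}\label{goal}
\frac{T_{m+1}}{E^2}\ge\ell^{-C(m+1)}|X|^2 .
\end{equation}
By \eqref{width}, the window $W_{m+1}$ then proves the theorem.

By Lemma~\ref{cascade}, either $N_m\le\ell^C$ on $X$, or $X$ lies on the side of the root and $N_m$ is constant on $X$ up to a bounded factor. The number of cells meeting $X$ is at most the maximum of $N_m$. So one of the following three cases occurs.

\smallskip
\emph{Case 1: a part of $X$ of relative length at least $\ell^{-C}$ lies in a cell with $N_m\le5$.} Let $X'$ be the middle third of this part. If $X'$ lies in some $J_{m+1}$, we put $X_{m+1}=X'$ and continue.

Otherwise $X'$ contains an endpoint $c$ of some $J_{m+1}$. We apply Lemma~\ref{closing} with $t=1$, $Y=Y^*=V_{m+1}$ and $\rho=\theta|X'|$. Conditions (a) and (b) hold by Lemma~\ref{continuation}. We have $E_0\asymp T_{m+1}\ge\eps$ by \eqref{ends} and Proposition~\ref{slope}. The bound for $a^*$ is in \eqref{crude} if $m\geq1$. If $m=0$, it follows by quasisymmetry from the relation $(a^*)^2\asymp c_*-c$ in the quadratic family.

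The resulting parameter $\la'$ is the centre of some $J_{m+1}$ in the same cell. By Lemma~\ref{precritical} at $c$ and Proposition~\ref{slope} at $\la'$,
\[
E\le\ell^{C(m+1)}\frac{\Pi N_m}{|X|},\qquad T_{m+1}\ge\ell^{-C(m+1)}\Pi^2N_m^2 ,
\]
and \eqref{goal} follows.

\smallskip
\emph{Case 2: a part of $X$ of relative length at least $\ell^{-C}$ lies in a cell with $N_m\ge6$.} Since $a_2\gtrsim1/D_m\gtrsim\eps^3$, the cell is covered by $O(\ell)$ admissible segments. So we may assume that this part lies in one of them. Let $X'$ be its middle third.

Suppose that $X'$ contains an endpoint $c$ of a first interval. We apply Lemma~\ref{closing} with $t=(N_m-1)p_m$, $Y=Y^*=U_m^2$ and $\rho=\theta|X'|$. Its conditions hold by Lemma~\ref{segments}, which gives $E_0\gtrsim a_2$. We obtain the centre of some $J_{m+1}$ with
\begin{equation}\label{first}
E\le\ell^{C(m+1)}\frac{\Pi}{|X'|},
\end{equation}
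and \eqref{goal} follows from Proposition~\ref{slope}.

Otherwise $X'$ lies in a first interval $J(Z)$. If it lies in some $J_{m+1}$, we put $X_{m+1}=X'$ and continue. If not, it contains an endpoint $c$ of some $J_{m+1}$. The disc $B(c,\theta|X'|)$ lies in the disc $\Delta^+$ of $\hat Z$, and hence in $\Delta(V_{m+1})$. By (P1) and Lemma~\ref{comparison}, we can apply Lemma~\ref{closing} with $t=1$, $Y=V_{m+1}$ and $Y^*=U_m^2$. We conclude as in Case~1.

\smallskip
\emph{Case 3: $X$ contains a cell $Q$ with $N=N_m\ge6$ and $|Q|\gtrsim|X|/N$.} Choose an admissible segment in $\overline Q$ of length $\gtrsim|Q|/\ell$, and let $X'$ be its middle third. If $X'$ contains an endpoint of a first interval, we obtain \eqref{first} as in Case~2.

Otherwise $X'$ lies in a first interval $J(Z)$, and we take for $\la'$ the centre of $J(Z)$. This is the centre of some $J_{m+1}$. Lemma~\ref{comparison}, applied to $\hat Z$ and to the endpoints of $I(Z)$, gives $E\asymp a_2/|J(Z)|$. So \eqref{first} holds here too.

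Since $\dist(\la',W_m)\ge|X|$, the last statement of Proposition~\ref{slope} now gives
\[
\frac{T_{m+1}}{E^2}\ge\ell^{-C(m+1)}\,\Pi^2N^2\,\frac{|X|}{|Q|}\cdot\frac{|Q|^2}{\Pi^2}\gtrsim\ell^{-C(m+1)}N|X|^2 .
\]
This proves \eqref{goal} in all cases, and with it Theorem~\ref{C}. \qed

\section{Proof of Theorem B}

By \cite{AM1} it is enough to estimate the measure of the nonregular parameters. Consider any renormalised family. By Theorem~\ref{moduli}, $|W_m|\le q_m|J_m|$, where $q_m=\min(1-\theta,Ce^{-m/C})$. The set $J_m\smallsetminus W_m$ consists of intervals $J_{m+1}$ and of nonregular points. A parameter that lies in some $J_m$ for every $m$ is also nonregular. Hence the nonregular parameters fill at least the proportion $\prod_m(1-q_m)>0$ of every $J_m$ and of every cell. Since $|\tau_u(J_0)|\asymp|u|$, they also fill a definite proportion of every window.

Let $\mathcal P$ be the set of nonisolated nonregular parameters. A gap $S$ of $\mathcal P$ is a full period doubling cascade. It runs from a Feigenbaum point to the root of a primitive window $W$, or of $W=[-2,1/4]$, and $|S|\asymp|W|$. We claim that, for each endpoint $e\ne1/4$ of $S$,
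\begin{equation}\label{side}
\Leb\big(\NR\cap(e-s,e+s)\big)\gtrsim s\qquad(0<s\le|S|).
\end{equation}

The Feigenbaum point lies in the successive doubling windows of $W$. Their lengths tend to $0$ with bounded ratios, by Theorem~\ref{horseshoe}(i). So one of them has length $\asymp s$ and lies in $(e-s,e+s)$.

At the root, write $W=W_m$ in the renormalised family of its parent. By Lemma~\ref{cascade}(iii), the cell with index $n\geq n_0$ consists of points at distance $\asymp|W|n^{-2}$ from $e$. The cells contained in $(e,e+s)$ therefore have total length $\gtrsim s$. This proves \eqref{side}.

Now let $c\in\mathcal P\cap[-2,-1]$, and put $J=(c-r/3,c+r/3)\cap[-2,0]$. If $\mathcal P$ fills half of $J$ we are done. Otherwise the gaps fill half of $J$. Each gap $S$ meeting $J$ has an endpoint $e\in J$, since $c\notin S$. The interval centred at $e$ with radius $|S\cap J|$ covers $S\cap J$ and lies in $(c-r,c+r)$. By the Vitali covering lemma, some disjoint subfamily of these intervals has total length $\gtrsim r$. Summing \eqref{side} over this subfamily proves the theorem. \qed

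\end{document}
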